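# Wavelet bases from heat kernel bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-negative self-adjoint operator $L$ with Gaussian upper heat kernel bounds, on any doubling metric measure space, has a Meyer wavelet basis. This is an orthonormal basis of rapidly decaying functions that are band-limited for $L$. It is an unconditional basis of every Hardy space $H^p_L$, $0<p<\infty$. No regularity, positivity or conservation property of the kernel is needed. We also construct unconditional wavelet bases for non-self-adjoint operators with a bounded $H^\infty$ calculus, and deduce that $H^1_L(\mathbb R^n)$ is isomorphic to the classical $H^1$. Finally, we obtain orthonormal Schauder bases of optimal degree for the continuous functions on every closed Riemannian manifold, including all spheres.

## 1. Introduction

### 1.1. Previous work

Meyer's wavelets [Me] are orthonormal, band-limited and rapidly decaying, and they form an unconditional basis of the classical Hardy spaces. When the Laplacian is replaced by a general operator $L$, the available substitutes are redundant frames.

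* Duong, Li, Song and Yan [DLSY] constructed frames for $H^1_L(\mathbb R^n)$ and $L^p(\mathbb R^n)$. They assume a bounded $H^\infty$ calculus, Gaussian bounds and Hölder continuity of the heat kernel.
* Band-limited localized frames exist on spheres [NPW], stratified groups [GM] and compact homogeneous manifolds [GP]. They also exist for self-adjoint operators with Gaussian, Hölder continuous, conservative heat kernels [CKP, KP].

The known bases are either tied to special structure or not band-limited for $L$. Bownik [Bo] constructed Meyer wavelets on $\mathbb R^n$ for all rational expansive dilations, and [KUW] gives bases adapted to certain Fourier multipliers. Spline bases of finite order exist on compact manifolds [CF] and stratified groups [Le]. Diffusion wavelets [CM] follow the spectrum of an operator up to a prescribed precision. The Auscher–Hytönen basis [AH] exists on every space of homogeneous type, but it has Hölder regularity and the cancellation $\int\psi=0$, which are in general unrelated to $L$.

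A related classical problem asks for polynomial Schauder bases of least degree in spaces of continuous functions [Ul]. On the circle it was solved by Privalov [Pr] and, with orthogonality, by Lorentz and Sahakian [LS]. See [Sk] for the interval and [DMP] for small degree growth on the two-torus. The uniformly bounded polynomial bases on spheres in [DR] answer a different question.

To my knowledge, band-limited localized orthonormal wavelet bases and Schauder bases of optimal degree were not known even on $S^2$. Nor was it known whether $H^1_L$ has an unconditional basis in the setting of [DLSY].

### 1.2. Setting

Let $(X,d,\mu)$ be a metric measure space. We assume that $V(x,r)=\mu(B(x,r))$ is positive and finite, and that $V(x,\lambda r)\le C\lambda^nV(x,r)$ for $\lambda\ge1$.

We use Christ's cubes [Ch, Theorem 11]. There are $\delta\in(0,1)$, $\kappa>0$ and nested partitions $\mathcal Q_\ell$ of $X$ modulo null sets, indexed by $\ell\in\delta^{\mathbb Z}$, with the following properties. Each $Q\in\mathcal Q_\ell$ has diameter at most $C_0\ell$, contains a ball of radius $c\ell$, and satisfies
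$$\mu\{x\in Q:d(x,X\setminus Q)\le t\ell\}\le Ct^\kappa\mu(Q)\qquad(t>0).\tag{1.1}$$
A cube always carries its *side* $\ell(Q)=\ell$. On $\mathbb R^n$ we take the usual dyadic cubes.

An operator $T$ *has an $r$-kernel* if its integral kernel satisfies, for every $N$,
$$|T(x,y)|\le C_NV(x,r)^{-1}(1+d(x,y)/r)^{-N}.$$
Our standing hypothesis, for some $m>0$, is:

**(K)** *$-L$ generates a bounded analytic semigroup on $L^2(X)$, and $H_r=e^{-r^mL}$ has an $r$-kernel, uniformly in $r>0$.*

This includes Gaussian bounds ($m=2$), sub-Gaussian bounds on fractals, and Gaussian bounds of higher order.

Put $\Psi_t=t^mLe^{-t^mL}$ and
$$S_Lf(x)=\Big(\int_0^\infty\!\!\int_{B(x,t)}|\Psi_tf|^2\,\frac{d\mu\,dt}{V(x,t)\,t}\Big)^{1/2}.$$
The Hardy space $H^p_L$ is the completion of $\{f\in\overline{\operatorname{Ran}L}:S_Lf\in L^p\}$ under $\|S_Lf\|_p$. In the setting of [DLSY] it equals $L^p$ for $1<p<\infty$; see [DY].

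Fix $b\in\delta^{-\mathbb N}$. A *wavelet system of order $M\le\infty$* is a family $\psi_{Q,i}$, $1\le i\le n_Q$, where $Q$ runs over the cubes with side in $b^{\mathbb Z}$ and $0\le n_Q\le C$, such that
$$|(\ell(Q)^mL)^k\psi_{Q,i}(x)|\le C_{k,N}\,\mu(Q)^{-1/2}\Big(1+\frac{d(x,Q)}{\ell(Q)}\Big)^{-N}\tag{1.2}$$
for all $N$ and all integers $k\ge-M$. Positive $k$ express smoothness relative to $L$. Negative $k$, with inverses taken on $\overline{\operatorname{Ran}L}$, express cancellation.

### 1.3. Results

For self-adjoint $L$, write $\Lambda=L^{1/m}$ and $E(\lambda)=1_{[0,\lambda]}(\Lambda)$.

**Theorem A.** *Let $L\ge0$ be self-adjoint and satisfy* (K). *There are $b\in\delta^{-\mathbb N}$, orthogonal projections $P_j$ with*
$$E(b^j)\le P_j\le E(b^{j+1})\qquad(j\in\mathbb Z),$$
*and a wavelet system of order $\infty$ with the following properties.*

1. *The wavelets with $\ell(Q)=b^{-j}$ form an orthonormal basis of $\operatorname{Ran}(P_{j+1}-P_j)$, so they have $\Lambda$-spectrum in $[b^j,b^{j+2}]$. The whole system is an orthonormal basis of $(\ker L)^\perp$.*
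2. *Each $\operatorname{Ran}P_j$ has an orthonormal basis of scaling functions, boundedly many for each cube of side $b^{-j}$, satisfying* (1.2) *with $k=0$.*
3. *For every $0<p<\infty$ the wavelets form an unconditional basis of $H^p_L$, and*
$$\Big\|\sum c_{Q,i}\psi_{Q,i}\Big\|_{H^p_L}\approx\Big\|\Big(\sum|c_{Q,i}|^2\frac{1_Q}{\mu(Q)}\Big)^{1/2}\Big\|_p.\tag{1.3}$$

**Theorem B.** *Let $L$ satisfy* (K), *be injective, and have a bounded $H^\infty$ calculus on $L^2$. For every $p_0>0$ and $M<\infty$ there is a wavelet system of order $M$ that is a Riesz basis of $L^2$ and, for all $p_0\le p<\infty$, an unconditional basis of $H^p_L$ satisfying* (1.3).

Thus the frames of [DLSY] can be replaced by bases, without the Hölder hypothesis, and also for $p<1$.

**Corollary C.** *For every $L$ on $\mathbb R^n$ as in Theorem B, the Banach space $H^1_L(\mathbb R^n)$ is isomorphic to $H^1(\mathbb R^n)$.*

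Now let $X$ be a closed connected Riemannian manifold and $L\ge0$ its Laplace–Beltrami operator. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $\sqrt L$. For a finite sum $f$ of eigenfunctions, let $\deg f$ be the least $\lambda$ with $E(\lambda)f=f$.

**Theorem D.** *For every $\varepsilon>0$ there is an orthonormal sequence $(\psi_k)$ that is a Schauder basis of $C(X)$ and of $L^p(X)$, $1\le p<\infty$, and satisfies*
$$\deg\psi_k\le(1+\varepsilon)\lambda_k\quad\text{for all }k.$$
*No orthonormal Schauder basis of $C(X)$ satisfies $\deg\psi_k\le(1+o(1))\lambda_k$.*

On $S^n$ the $\psi_k$ are polynomials. For $n=1$ the existence statement is the theorem of Lorentz and Sahakian.

In all these results the factor $b$ is large and depends on the data. We claim no translation or dilation structure.

### 1.4. The idea

A projection with a localized kernel need not have a localized orthonormal basis. The lowest Landau level is a counterexample, for topological reasons [LT]. The obstruction disappears for projections that are *close in norm to operators that are block diagonal over the cubes*.

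We produce such projections by cutting the heat operator into diagonal blocks, at a scale much smaller than the cubes. By (1.1), the cut operator is almost $1$ on low frequencies and almost $0$ on high frequencies. We round it to a block diagonal projection, and then make both frequency conditions exact by a small local perturbation.

## 2. Local operators

Unmarked norms are $L^2$ norms or operator norms on $L^2$. For cubes $Q,Q'$ of sides $\ell,\ell'$, and for $s,t>0$, put
$$w(Q,Q')=\frac{\max(\ell,\ell')+d(Q,Q')}{\min(\ell,\ell')},\qquad\beta(s,t)=\min(s/t,t/s).$$
By doubling, $\mu(Q')\le Cw^n\mu(Q)$, and at most $C\lambda^n$ cubes $Q'\in\mathcal Q_{\ell'}$ have $w(Q,Q')\le\lambda$. Since $w\ge1/\beta(\ell,\ell')$,
$$\sum_{Q'\in\mathcal Q_{\ell'}}w(Q,Q')^{-n-1}\le C\beta(\ell,\ell').\tag{2.1}$$

Call $T$ *$r$-local* if, for all $N$ and all measurable sets $Y,Z$,
$$\|1_YT1_Z\|\le C_N(1+d(Y,Z)/r)^{-N}.$$
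An $r$-local operator is $r'$-local with the same constants for $r'\ge r$. An operator with an $r$-kernel is $r$-local by Schur's test. All locality statements below are quantitative: the constants in a conclusion depend on those in the hypotheses, and never on the scale.

Let $\mathcal D_\ell$ be the von Neumann algebra of operators commuting with $1_Q$ for all $Q\in\mathcal Q_\ell$. Its elements are $\ell$-local. The map
$$\mathbb E_\ell T=\sum_{Q\in\mathcal Q_\ell}1_QT1_Q$$
is a contractive projection onto $\mathcal D_\ell$, and $\mathbb E_\ell(BT)=B\,\mathbb E_\ell T$ for $B\in\mathcal D_\ell$. In particular, $\|T-\mathbb E_\ell T\|\le2\operatorname{dist}(T,\mathcal D_\ell)$.

The next lemma collects standard facts; compare [Ja].

**Lemma 2.1.**

(a) *Sums, products and adjoints of $r$-local operators are $r$-local. So is a bounded inverse, with constants depending also on its norm. If $T=T^*$ is $r$-local and $F\in C^\infty(\mathbb R)$, then $F(T)$ is $r$-local.*

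(b) *If $T$ is $r$-local, $\ell(Q)\approx r$ and $e\in L^2(Q)$, then*
$$|H_rTe(x)|\le C_N\mu(Q)^{-1/2}(1+d(x,Q)/r)^{-N}\|e\|.$$
*Moreover, $\|H_rT1_Q\|_{HS}\le C$, and $H_rTH_r$ has an $r$-kernel.*

(c) *For each integer $i\ge0$, $(r^mL)^iH_r=H_{r'}T$, where $r'=2^{-1/m}r$ and $T$ is $r$-local.*

(d) *Let $L$ be self-adjoint, and let $\varphi\in C_c^\infty[0,\infty)$ be constant near $0$. Then $\varphi(r\Lambda)=H_rTH_r$ with $T$ $r$-local.*

*Proof.* (a) For a bounded real function $\rho$ with Lipschitz constant at most $1/r$, write $\partial T=\rho T-T\rho$. We claim that $T$ is $r$-local if and only if $\|\partial^kT\|\le C_k$ for all $k\ge0$ and all such $\rho$.

If $T$ is local and $Q,Q'$ have a common side $\approx r$, then
$$\|1_Q(\partial^kT)1_{Q'}\|\le C_kw(Q,Q')^k\|1_QT1_{Q'}\|,$$
and Schur's test applies by (2.1). Conversely, the choice $\rho=\min(d(\cdot,Z),d(Y,Z))/r$ gives $1_Y(\partial^kT)1_Z=(d(Y,Z)/r)^k1_YT1_Z$. This proves the claim.

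The algebraic assertions now follow from the Leibniz rule and $\partial(T^{-1})=-T^{-1}(\partial T)T^{-1}$. For $T=T^*$, Duhamel's formula gives $\|\partial^ke^{isT}\|\le C_k(1+|s|)^k$. Cut $F$ off outside the spectrum and apply Fourier inversion.

(b) Sum over the cubes $Q'$ of side $\ell(Q)$:
$$|H_rTe(x)|\le\sum_{Q'}\|1_{Q'}H_r(x,\cdot)\|\,\|1_{Q'}T1_Q\|\,\|e\|.$$
The first factor is at most $C_N\mu(Q')^{-1/2}(1+d(x,Q')/r)^{-N}$. Doubling and (2.1) give the pointwise bound. Squaring and integrating in $x$ gives the Hilbert–Schmidt bound. For the kernel bound, take $e=1_QH_r(\cdot,y)$ and sum over $Q$.

(c) Let $F(u)=1_Ye^{-ut^mL}1_Z$ for $1\le u\le2$. Analyticity bounds $F''$, so Taylor's formula gives $\|F'(1)\|\le C\sup\|F\|^{1/2}$. Hence $\Psi_t$ is $t$-local. For $i\ge1$, the operator $(r^mL)^ie^{-r^mL/2}$ is a constant multiple of $\Psi_t^i$ with $t^m=r^m/(2i)$.

(d) Take $T=F(H_r)$, where $F(x)=x^{-2}\varphi((-\log x)^{1/m})$ on $(0,1]$. This function extends smoothly to $\mathbb R$. ∎

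Let $\chi$ be the indicator function of $\{\operatorname{Re}z>1/2\}$. Part (b) below uses the classical intertwiner of two nearby projections [Ka, §I.4.6].

**Lemma 2.2.** *For each $K$ there are $\varepsilon_K,C_K>0$ with the following properties.*

(a) *If $\|A\|\le K$ and $\|A^2-A\|\le\varepsilon_K$, then $\chi(A)$ is an idempotent and*
$$\|\chi(A)-A\|\le C_K\|A^2-A\|,\qquad\chi(A)=AYA,\qquad1-\chi(A)=(1-A)Y'(1-A),$$
*where $\|Y\|,\|Y'\|\le C_K$. If $A$ is $r$-local, so are $\chi(A)$, $Y$ and $Y'$.*

(b) *Let $D$ be an $\ell$-local idempotent with $\|D\|\le K$ and $\operatorname{dist}(D,\mathcal D_\ell)\le\varepsilon_K$. Then $D=U\Delta U^{-1}$, where $U^{\pm1}$ are $\ell$-local, $\Delta\in\mathcal D_\ell$ is an idempotent, and $\|D-\Delta\|\le C_K\operatorname{dist}(D,\mathcal D_\ell)$. If $D=D^*$, we can take $\Delta=\Delta^*$ and $U$ unitary.*

(c) *Suppose in addition that $D=H_sT$, with $s\approx\ell$ and $T$ $\ell$-local. Then the spaces $\mathcal H_Q=\Delta L^2(Q)$, $Q\in\mathcal Q_\ell$, have bounded dimension. If $(e_{Q,i})_i$ are orthonormal bases of these spaces, then the functions $Ue_{Q,i}$ form a Riesz basis of $\operatorname{Ran}D$ and satisfy* (1.2) *with $k=0$. They are orthonormal if $D=D^*$.*

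*Proof.* (a) We have $(z-A)(z-1+A)=z(z-1)-(A^2-A)$. Outside the open discs of radius $1/3$ about $0$ and $1$, $|z(z-1)|\ge2/9$. For $\varepsilon_K\le1/9$, the spectrum therefore lies in these discs, and the resolvent is bounded by $C_K$ on their boundaries. Apply the Cauchy integral and Lemma 2.1(a) to the functions
$$\chi,\qquad\frac{\chi-z}{z^2-z},\qquad\frac{\chi}{z^2},\qquad\frac{1-\chi}{(1-z)^2}.$$

(b) Put $\Delta=\chi(\mathbb E_\ell D)$ and
$$U=D\Delta+(1-D)(1-\Delta)=1+(D-\Delta)(2\Delta-1).$$
Then $U\Delta=DU$, and $\|U-1\|\le1/2$ for small $\varepsilon_K$. In the self-adjoint case $U^*U$ commutes with $\Delta$, and we replace $U$ by $U(U^*U)^{-1/2}$.

(c) The rank of an idempotent is at most the square of its Hilbert–Schmidt norm. Apply Lemma 2.1(b) to $\Delta1_Q=U^{-1}H_sTU1_Q$ and to $Ue_{Q,i}=H_sTUe_{Q,i}$. ∎

## 3. The multiresolution analysis

The key lemma does not use self-adjointness.

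**Lemma 3.1.** *There are $C,\theta>0$ such that, for $0<\tau<1$ and $0<r\le\ell$, the operator $B=\mathbb E_\ell H_{\tau r}$ satisfies*
$$\|(1-B)H_r\|+\|H_r(1-B)\|+\|(1-H_{\tau^2r})B\|+\|B(1-H_{\tau^2r})\|\le C\tau^\theta.$$

*Proof.* Write $\mathbb E=\mathbb E_\ell$. We first show that if $t\le\ell$ and $T$ has a $t$-kernel, then
$$\|(H_{\tau t}-\mathbb EH_{\tau t})T\|\le C\tau^\theta.\tag{3.1}$$
Let $Q(x)\in\mathcal Q_\ell$ be the cube containing $x$, and let
$$Z=\{x:d(x,X\setminus Q(x))\le\tau^{1/2}t\}.$$
The kernel of $(H_{\tau t}-\mathbb EH_{\tau t})1_{X\setminus Z}$ vanishes unless $d(x,y)>\tau^{-1/2}(\tau t)$. By Schur's test, this operator has norm at most $C\tau$.

Next choose a side $\ell'\in(\delta t,t]$. Nestedness and (1.1) give $\mu(Z\cap Q')\le C\tau^{\kappa/2}\mu(Q')$ for all $Q'\in\mathcal Q_{\ell'}$. The majorant of a $t$-kernel is essentially constant on each such cube, so
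$$\sup_y\int_Z|T(x,y)|\,d\mu(x)\le C\tau^{\kappa/2}.$$
Schur's test gives $\|1_ZT\|\le C\tau^{\kappa/4}$, and (3.1) follows.

Analyticity gives $\|(1-H_{\tau t})H_t\|\le C\tau^m$. Taking $\theta\le m$, we deduce from (3.1) that
$$\|(1-\mathbb EH_{\tau t})H_t\|\le C\tau^\theta\qquad(t\le\ell).\tag{3.2}$$
The case $t=r$ bounds the first term of the lemma.

Let $B'=\mathbb EH_{\tau^2r}$. Then
$$(1-H_{\tau^2r})B=\mathbb E\big[(1-B')H_{\tau r}\big]+(B'-H_{\tau^2r})B.$$
Since $B$ has a $\tau r$-kernel, (3.2) and (3.1) with $t=\tau r$ bound the two summands. This bounds the third term. The other two follow by applying the same argument to $L^*$, which also satisfies (K). ∎

For the rest of this section $L$ is self-adjoint. The projection $G$ in the next statement is needed only for Theorem D.

**Proposition 3.2.** *For every sufficiently small $\eta>0$ there is $b\in\delta^{-\mathbb N}$, $b\ge8$, with the following property. Let $1<\gamma\le2$ and $r\le\ell\le Rr$. Let $G$ be an $r$-local orthogonal projection, possibly zero, with*
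$$G\le E(b/(\gamma r))-E(\gamma/r),\qquad\operatorname{dist}(G,\mathcal D_\ell)\le\eta.$$
*Then there is an $r$-local orthogonal projection $P$ with*
$$E(1/r)+G\le P\le E(b/r),\qquad\operatorname{dist}(P,\mathcal D_\ell)\le C\eta.$$
*Here $C$ is absolute. The locality constants of $P$ may depend on $\eta,\gamma,R$ and those of $G$.*

*Proof.* All $O(\eta)$ terms in this proof have absolute constants.

*Step 1: a block diagonal approximation.* Let $B$ be as in Lemma 3.1. The operator $H_r$ is at least $e^{-2^m}$ on $\operatorname{Ran}E(2/r)$. If $b\ge2\tau^{-2}$, then $1-H_{\tau^2r}$ is at least $1/2$ on $\operatorname{Ran}(1-E(b/(2r)))$. Choosing first $\tau$ and then $b$, we obtain
$$\|(1-B)E(2/r)\|\le\eta,\qquad\|B(1-E(b/(2r)))\|\le\eta.$$
Define
$$K_{\rm lo}=E(\gamma/r)+G,\qquad K_{\rm hi}=1-E(b/(\gamma r)),\qquad B_1=1-(1-G)(1-B)(1-G).$$
The operators
$$(1-B_1)K_{\rm lo}=(1-G)(1-B)E(\gamma/r),\qquad B_1K_{\rm hi}=(1-G)BK_{\rm hi}$$
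have norm at most $\eta$. Also $\|B_1-\mathbb E_\ell B_1\|=O(\eta)$.

Let $\Pi=\chi(\mathbb E_\ell B_1)$, defined by the spectral theorem. No spectral gap is needed here: $\Pi$ is local because it lies in $\mathcal D_\ell$. Since $\chi(x)\le2|x|$ and $1-\chi(x)\le2|1-x|$ on $\mathbb R$,
$$\|(1-\Pi)K_{\rm lo}\|+\|\Pi K_{\rm hi}\|=O(\eta).\tag{3.3}$$

*Step 2: exact frequency conditions.* Choose smooth functions $\varphi_1,\varphi_2:[0,\infty)\to[0,1]$. Let $\varphi_1$ equal $1$ on $[0,1]$ and $0$ on $[\gamma,\infty)$. Let $\varphi_2$ equal $1$ on $[0,b/\gamma]$ and $0$ on $[b,\infty)$. Set
$$u=1-G-\varphi_1(r\Lambda),\qquad v=\varphi_2(r\Lambda),\qquad A=v\big(1-u(1-\Pi)u\big)v.$$
The operators $u,v$ are self-adjoint contractions, with $1-u=K_{\rm lo}(1-u)$ and $1-v=K_{\rm hi}(1-v)$. Hence (3.3) gives $\|A-\Pi\|=O(\eta)$.

The operator $A$ is self-adjoint and $r$-local. On $\operatorname{Ran}(E(1/r)+G)$ we have $u=0$ and $v=1$, so $A=1$ there. On $\operatorname{Ran}(1-E(b/r))$ we have $A=0$. By Lemma 2.2(a), $P=\chi(A)$ has all the required properties. ∎

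**Proof of Theorem A, parts 1 and 2.** Fix a small $\eta$. Apply Proposition 3.2 with $G=0$, $\gamma=2$ and $r=\ell=b^{-j}$ to obtain $P_j$.

We have $P_j\le E(b^{j+1})\le P_{j+1}$. So the $D_j=P_{j+1}-P_j$ are mutually orthogonal projections, and their sum is $1-E(0)$. Each $D_j$ is $b^{-j}$-local. Since $\mathcal D_{b^{-j-1}}\subset\mathcal D_{b^{-j}}$, it lies within $2C\eta$ of $\mathcal D_{b^{-j}}$.

For $k\in\mathbb Z$, choose $\varphi\in C_c^\infty(0,\infty)$ equal to $\lambda^{mk}$ on $[1,b^2]$. By Lemma 2.1(d),
$$(r^mL)^kD_j=\varphi(r\Lambda)D_j=H_rT$$
with $T$ $r$-local. Lemma 2.2 now gives an orthonormal basis $\psi_{Q,i}=U_je_{Q,i}$ of $\operatorname{Ran}D_j$, and Lemma 2.1(b) gives (1.2) for every $k$.

For part 2, apply the same argument to $P_j$, with $\varphi=1$ on $[0,b]$. ∎

## 4. Hardy spaces

This section uses only (K). It follows the almost diagonal method of Frazier and Jawerth [FJ].

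For a sequence $c=(c_Q)$ of scalars or Hilbert space vectors, indexed by all cubes, write $|c|=(\|c_Q\|)_Q$ and
$$\|c\|_{f^p}=\Big\|\Big(\sum_Q\|c_Q\|^2\mu(Q)^{-1}1_Q\Big)^{1/2}\Big\|_p.$$
Note that $f^2=\ell^2$. Missing entries are taken to be zero, and inequalities between sequences are entrywise.

Fix $0<p_0\le1$, put $\rho=p_0/2$, and fix $N\ge n/\rho+2n+1$. For cubes $Q,Q'$ of sides $\ell,\ell'$, define
$$\Omega_{QQ'}=w(Q,Q')^{-N},\qquad\Omega'_{QQ'}=1_{\ell<\ell'}\Big(\frac\ell{\ell'}\Big)^m\Big(\frac{\mu(Q)}{\mu(Q')}\Big)^{1/2}\Big(1+\frac{d(Q,Q')}{\ell'}\Big)^{-N}.$$

**Lemma 4.1.** *The matrices $\Omega,\Omega'$ are bounded on $f^p$ for $p_0\le p<\infty$. There is $\Gamma$, independent of $p$, such that $\|\Omega^k\|_{f^p\to f^p}\le C_p\Gamma^k$ for all $k$.*

*Proof.* Let $g_\ell=\sum_{Q\in\mathcal Q_\ell}|c_Q|\mu(Q)^{-1/2}1_Q$ and $g_\ell^*=(\mathcal Mg_\ell^\rho)^{1/\rho}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. By doubling,
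$$|c_{Q'}|\mu(Q')^{-1/2}\le C(1+d(x,Q')/\ell')^{n/\rho}g^*_{\ell'}(x).$$
Together with (2.1) and $\mu(Q')\le Cw^n\mu(Q)$, this gives, for $x\in Q$,
$$\mu(Q)^{-1/2}\big((\Omega+\Omega')|c|\big)_Q\le C\sum_{\ell'}\beta(\ell,\ell')^{\min(1,m)}g^*_{\ell'}(x).$$
Boundedness follows from Young's inequality and the Fefferman–Stein theorem that $\mathcal M$ is bounded on $L^{p/\rho}(\ell^{2/\rho})$ [GLY].

The resulting bound $\Gamma$ is uniform for $p_0\le p\le2$. For $p>2$, use the symmetry of $\Omega$ and the duality $(f^{p'})^*=f^p$. This duality holds because, by the same maximal theorem, averaging over cubes projects $L^{p'}(\ell^2)$ boundedly onto its subspace $f^{p'}$. ∎

We shall use the following observation, obtained by taking the geometric mean of two bounds. If $T$ is $\max(\ell,\ell')$-local, then
$$\|T\|\le\epsilon^2\beta(\ell,\ell')^{2N}\quad\Longrightarrow\quad\|1_QT1_{Q'}\|\le C\epsilon\,\Omega_{QQ'}.\tag{4.1}$$

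Let $I_Q=(C_0\ell(Q),C_0\ell(Q)/\delta]$. For integers $l\ge1$, put
$$(\sigma^lf)_Q=\Big(\int_{I_Q}\|1_Q\Psi_t^lf\|^2\frac{dt}t\Big)^{1/2}.$$
For $f\in\overline{\operatorname{Ran}L}$, Calderón's formula $f=c\int_0^\infty\Psi_s^{k+l}f\,ds/s$ holds as an improper integral in $L^2$. Hence, for every bounded $T$,
$$\|Tf\|\le C\sum_{Q'}\sup_{s\in I_{Q'}}\|T\Psi_s^k1_{Q'}\|\,(\sigma^lf)_{Q'}.\tag{4.2}$$

**Lemma 4.2.** *For $f\in\overline{\operatorname{Ran}L}$, $l\ge1$ and $p_0\le p<\infty$, we have $\|S_Lf\|_p\approx\|\sigma^lf\|_{f^p}$.*

*Proof.* If $x\in Q$ and $t\in I_Q$, then $B(x,t)$ contains $Q$. It is also covered by the cubes $Q'$ of the same side with $w(Q,Q')\le C$. Lemma 4.1 therefore gives the case $l=1$.

It remains to prove $\sigma^if\le C(\Omega+\Omega')\sigma^lf$ for all $i,l\ge1$. Apply (4.2) to $T=1_Q\Psi_t^i$, with $t\in I_Q$ and $mk\ge2N$. If $\ell'\le\ell$, then $\|\Psi_t^i\Psi_s^k\|\le C(s/t)^{mk}$, and (4.1) applies. If $\ell<\ell'$, write
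$$\Psi_t^i\Psi_s^k=(t/s)^{mi}(s^mL)^{i+k}e^{-ks^mL}H_t^i.$$
Lemma 2.1(c) and (b) then give $\|1_Q\Psi_t^i\Psi_s^k1_{Q'}\|\le C\Omega'_{QQ'}$. ∎

Write $r_j=b^{-j}$. Suppose that $D_j=U_j\Delta_jU_j^{-1}$, $j\in\mathbb Z$, are idempotents as in Lemma 2.2(b) and (c), with $\ell=r_j$. Suppose also that, for some $M$,
$$\|\Psi_t^MD_j\|+\|D_j\Psi_t^M\|\le C\beta(t,r_j)^{2N}.\tag{4.3}$$
For $Q\in\mathcal Q_{r_j}$ and $c_Q\in\mathcal H_Q$, define the analysis and synthesis maps
$$(\Theta f)_Q=1_QU_j^{-1}D_jf\in\mathcal H_Q,\qquad\Xi c=\sum_j\sum_{Q\in\mathcal Q_{r_j}}U_jc_Q.$$
Apply (4.1) to $U_j^{-1}D_j\Psi_s^M$ and to $\Psi_t^MD_jU_j$, and use (4.2). This yields
$$|\Theta f|\le C\,\Omega\,\sigma^Mf,\qquad\sigma^M(\Xi c)\le C\,\Omega|c|\tag{4.4}$$
for $f\in\overline{\operatorname{Ran}L}$ and finitely supported $c$. The second inequality extends to $c\in\ell^2$ once $\Xi:\ell^2\to L^2$ is known to be bounded.

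**Proof of Theorem A, part 3.** Given $p$, take $p_0\le\min(p,1)$. By the spectral theorem, (4.3) holds whenever $mM\ge2N$. The map $\Xi:\ell^2\to\overline{\operatorname{Ran}L}$ is unitary, with inverse $\Theta$. By (4.4) and Lemmas 4.1 and 4.2,
$$\|S_L\Xi c\|_p\approx\|c\|_{f^p}\qquad(c\in\ell^2),\tag{4.5}$$
where both sides may be infinite.

Thus $\Xi$ maps $\ell^2\cap f^p$ bijectively onto the space whose completion is $H^p_L$. Finitely supported sequences are dense in $f^p$. So $\Xi$ extends to an isomorphism from $\{c\in f^p:c_Q\in\mathcal H_Q\}$ onto $H^p_L$. The vectors $e_{Q,i}$ form an unconditional basis of the former space, and their images are the wavelets. ∎

## 5. Non-self-adjoint operators

Two tools of Section 3 are now missing: spectral projections of $B$, and compactly supported functions of $L$. The next lemma replaces the first. It is a quantitative form of the two-sided exchange property of Khurana, Lam and Nielsen [KLN], and we prove it directly.

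**Lemma 5.1.** *Let $B$ belong to a von Neumann algebra. The algebra contains an idempotent $\Pi$ and elements $Y,Y'$ such that*
$$\Pi=BYB,\qquad1-\Pi=(1-B)Y'(1-B),$$
*with all norms bounded in terms of $\|B\|$.*

*Proof.* Put $a=B^2(3-2B)$, so that $1-a=(1-B)^2(1+2B)$. Put $c=a(1-a)$. We first solve
$$z(a+cz)=1+(1-a)z.\tag{5.1}$$

Let $\pi=1_{[1/4,\infty)}(aa^*)$ and $g=a^*(aa^*)^{-1}\pi$, with the inverse taken on $\operatorname{Ran}\pi$. Then
$$ag=\pi,\qquad g=g\pi,\qquad\|g\|\le2,\qquad\|(1-\pi)a\|\le1/2.$$
By a Neumann series, $y=1-a(1-\pi)$ is invertible and $\|y^{-1}\|\le1+2\|a\|$. Set $z=(g-1+\pi)y^{-1}$.

Since $y\pi=\pi$ and $y(1-\pi)=(1-a)(1-\pi)$, we have
$$z\pi=g,\qquad z(1-a)(1-\pi)=-(1-\pi).$$
Multiplied on the right by $\pi$, both sides of (5.1) become $g$. Multiplied on the right by $(1-a)(1-\pi)$, both become $0$. These two multipliers sum to the invertible element $y$, so (5.1) holds.

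Factor $c=c_1c_2$, with $c_1=B(1-B)$ and $c_2=(3-2B)(1+2B)B(1-B)$. Put $\Pi=a+c_1zc_2$. By (5.1),
$$\Pi^2-\Pi=c_1(-1+az+za+zcz-z)c_2=0.$$
The two factorizations follow from the formulas for $a$, $1-a$, $c_1$ and $c_2$. ∎

**Proposition 5.2.** *There is $K$ with the following property. For each integer $M\ge1$, each $\eta\in(0,1)$ and each $r\in\delta^{\mathbb Z}$, there are idempotents $\Pi\in\mathcal D_r$ and $P$ with $\|\Pi\|\le K$, $\|P-\Pi\|\le\eta$ and*
$$P=HYH,\qquad1-P=(1-H)^MY'(1-H)^M.$$
*Here $Y,Y'$ are $r$-local, and $H=e^{-hL}$ with $h\in2^{\mathbb Z}$ and $h\approx r^m$. The constants other than $K$ may depend on $M$ and $\eta$.*

*Proof.* Let $t$ be the largest power of $2$ with $t\le r^m$, and take $\tau$ with $\tau^m\in2^{-\mathbb N}$. Put $H'=e^{-tL}$ and $H=e^{-\tau^{2m}tL}$. Then $H'$ is a power of $H$.

Apply Lemma 5.1 to $B=\mathbb E_re^{-\tau^mtL}\in\mathcal D_r$, whose norm is bounded independently of $\tau$. By Lemma 3.1, the four operators
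$$(1-\Pi)H',\qquad H'(1-\Pi),\qquad\Pi(1-H),\qquad(1-H)\Pi$$
have norm $O(\tau^\theta)$. Set
$$u=(1-H')^M,\qquad v=1-(1-H)^M,\qquad A=v\big(1-u(1-\Pi)u\big)v.$$
Then $\|A-\Pi\|\le C_M\tau^\theta$.

Within the algebra of $r$-local operators, $A$ is divisible by $H$ on either side. Likewise, $1-A=(1-v^2)+vu(1-\Pi)uv$ is divisible by $(1-H)^M$ on either side. Fix $\tau$ small, take $P=\chi(A)$, and apply Lemma 2.2(a). ∎

**Proof of Theorem B.** We may assume $p_0\le1$. Take $N$ as in Section 4, and increase $M$ so that $\nu=mM\ge4N+4$. Fix $\eta$ small in terms of $K$. Let $P_j$, $\Pi_j$ and $h_j$ be given by Proposition 5.2 at scale $r_j=b^{-j}$.

The number $b$ will be chosen last. *Unless stated otherwise, the constants below do not depend on $b$.*

*Step 1: almost nested idempotents.* Analyticity gives $\|(1-e^{-hL})^Me^{-tL}\|\le C(h/t)^M$. The factorizations in Proposition 5.2 therefore imply
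$$\|P_j(1-P_k)\|+\|(1-P_k)P_j\|\le Cb^{-\nu(k-j)}\qquad(k>j).\tag{5.2}$$
In the same way,
$$\|\Psi_t^MP_j\|\le C(t/r_j)^\nu,\qquad\|\Psi_t^M(1-P_j)\|\le C(r_j/t)^\nu,\tag{5.3}$$
and these bounds also hold with the factors reversed.

Put $F_j=P_{j+1}-P_j$. Then
$$F_j^2-F_j=(1-P_{j+1})P_j+P_j(1-P_{j+1}).$$
For large $b$, Lemma 2.2(a) gives an $r_j$-local idempotent $D_j=\chi(F_j)=F_jY_jF_j$. The error $R_j=D_j-F_j$ has norm at most $Cb^{-\nu}$. Hence $\|D_j\|\le2K+3$ and $\operatorname{dist}(D_j,\mathcal D_{r_j})\le3\eta$ for large $b$. Lemma 2.2(b) gives $D_j=U_j\Delta_jU_j^{-1}$, with locality constants independent of $b$.

For $j<k$, expand
$$F_jF_k=(P_{j+1}-P_j)\big((1-P_k)-(1-P_{k+1})\big).$$
Each term either vanishes or has an index gap of at least $\max(1,k-j-1)\ge(k-j)/2$. The product $F_kF_j$ is treated in the same way. By (5.2),
$$\|D_jD_k\|\le Cb^{-\nu|j-k|/2}\qquad(j\ne k).\tag{5.4}$$
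By (5.3), each $T\in\{F_j,D_j,R_j\}$ satisfies
$$\|\Psi_t^MT\|+\|T\Psi_t^M\|\le C\min(bt/r_j,\ r_j/t)^\nu.\tag{5.5}$$

*Step 2: the wavelets.* In this step the constants may depend on $b$. Let $h=h_{j+1}$ and $H=e^{-hL}$. Since $e^{-h_jL}$ is a power of $H$, the operator $F_j$ is left divisible, among $r_j$-local operators, both by $H$ and by $(1-H)^M$. The polynomials $x$ and $(1-x)^M$ are coprime, so
$$D_j=H(1-H)^MT=(hL)^MH\Big(\int_0^1e^{-uhL}du\Big)^MT$$
with $T$ $r_j$-local. By Lemmas 2.2(c) and 2.1(b), (c), the functions $\psi_{Q,i}=U_je_{Q,i}$ form a wavelet system of order $M$.

Estimate (5.5) implies (4.3), so (4.4) holds. The $H^\infty$ calculus gives the quadratic estimates [Mc]
$$\int_0^\infty\|\Psi_t^Mf\|^2\frac{dt}t\approx\|f\|^2.$$
Hence $\Theta:L^2\to\ell^2$ and $\Xi:\ell^2\to L^2$ are bounded.

*Step 3: $\Xi$ is onto.* By Proposition 5.2, $P_j\to1$ strongly as $j\to\infty$. Since $L$ is injective, $P_j\to0$ strongly as $j\to-\infty$. Therefore
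$$\Xi\Theta=\sum_jD_j=1+\sum_jR_j,$$
with strong convergence. We have $\min(b^{-1},bt/r_j)\le(t/r_j)^{1/2}$ and $\nu\ge7$. So (5.5) and $\|R_j\|\le Cb^{-\nu}$ give
$$\|\Psi_t^MR_j\Psi_s^M\|\le C\min\big(b^{-1},\beta(t,r_j)^{1/2},\beta(s,r_j)^{1/2}\big)^\nu\le Cb^{-1}\beta(t,r_j)^2\beta(s,r_j).$$
The sum over $j$ is at most $Cb^{-1}\beta(t,s)$. Calderón's formula, Schur's test on $L^2(dt/t)$ and the quadratic estimates give $\|\sum_jR_j\|\le C/b$. Thus $\Xi\Theta$ is invertible for large $b$.

*Step 4: $\Xi$ is bounded below.* Consider the block of $\Theta\Xi-1$ indexed by $Q\in\mathcal Q_{r_j}$ and $Q'\in\mathcal Q_{r_k}$. It vanishes if $j=k$. If $j\ne k$, it equals $1_QU_j^{-1}D_jD_kU_k1_{Q'}$. By (5.4), (4.1) and $\nu/2\ge2N+2$,
$$|(\Theta\Xi-1)c|\le Cb^{-1}\Omega|c|.$$
Take $b>2C\Gamma$. By Lemma 4.1, the Neumann series for $(\Theta\Xi)^{-1}$ converges on every $f^p$ with $p_0\le p<\infty$.

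It follows that $\Xi:\ell^2\to L^2$ is an isomorphism, so the wavelets form a Riesz basis. It also follows that $\|c\|_{f^p}\le C_p\|\Theta\Xi c\|_{f^p}$ for $c\in\ell^2$. With (4.4), this proves (4.5). The argument following (4.5) completes the proof. ∎

**Proof of Corollary C.** Let $H^1_d$ be the dyadic Hardy space on $[0,1)$. We use three classical facts.

1. $H^1(\mathbb R^n)\cong H^1_d\cong(\sum H^1_d)_{\ell^1}$ [Ma, Mü2].
2. $H^1(\mathbb R^n)$ is isomorphic to the sum of $2^n-1$ copies of $f^1$ [Me].
3. Let $\mathcal C$ be a family of dyadic intervals such that the points lying in infinitely many of its members form a set of positive measure. Then the Haar functions indexed by $\mathcal C$ span a subspace of $H^1_d$ isomorphic to $H^1_d$ [Mü1].

By (1.3), the boundedness of $n_Q$, and facts 1 and 2, $H^1_L$ is isomorphic to a complemented subspace of $H^1_d$.

For the reverse embedding, we claim that if $\eta$ is small and $b$ is large, then
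$$Q\in\mathcal Q_{r_j},\quad n_Q=0\qquad\Longrightarrow\qquad\Pi_{j+1}1_Q=0.$$
Let $Q'\subset Q$ have side $r_{j+1}$. Then $\Delta_j1_{Q'}=0$, and
$$\|P_j1_{Q'}\|\le C\|e^{-h_jL}1_{Q'}\|_{HS}\le Cb^{-n/2}.$$
Also $\|\Pi_{j+1}-P_j-\Delta_j\|\le C_K\eta+Cb^{-\nu}$. So the idempotent $\Pi_{j+1}1_{Q'}$ has norm less than $1$, and it vanishes. This proves the claim.

Let $Z$ be a bounded measurable set that meets no cube of side $r_j$, $j\ge j_0$, with $n_Q\ge1$. For $f=1_Z$, the claim gives $\|P_{j+1}f\|\le\eta\|f\|$ for all $j\ge j_0$. Since $P_jf\to f$, the set $Z$ is null. Hence almost every point of $[0,1)^n$ lies in infinitely many cubes $Q\subset[0,1)^n$ with $n_Q\ge1$.

Interlacing binary digits carries these cubes to dyadic intervals and preserves measure. By (1.3) and fact 3, the corresponding wavelets $\psi_{Q,1}$ span a complemented copy of $H^1_d$ in $H^1_L$. Pełczyński's decomposition method and fact 1 finish the proof. ∎

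## 6. Schauder bases of optimal degree

Let $X$ be a closed connected Riemannian manifold of dimension $n$. Its Laplace–Beltrami operator satisfies (K) with $m=2$. Weyl's law states that
$$\mathcal N(\lambda):=\operatorname{rank}E(\lambda)\sim c_X\lambda^n.$$

We first fill most of each narrow spectral window with localized functions. The eigenvalue count is in the spirit of Landau [La].

**Lemma 6.1.** *Let $J',J\subset(0,\infty)$ be compact intervals with $J'\subset\operatorname{int}J$, and let $\eta',\varepsilon'>0$. For every sufficiently large $R\in\delta^{-\mathbb N}$ and all $r\in\delta^{\mathbb N}$, there is an $r$-local orthogonal projection $G\le1_J(r\Lambda)$ with*
$$\operatorname{dist}(G,\mathcal D_{Rr})\le\eta',\qquad\operatorname{rank}G\ge\operatorname{rank}1_{J'}(r\Lambda)-\varepsilon'r^{-n}.$$

*Proof.* Take a smooth $\varphi$ with $1_{J'}\le\varphi\le1_J$. Put $T=\varphi(r\Lambda)$, $\mathbb E=\mathbb E_{Rr}$ and $\Pi=1_{[1-\xi,1]}(\mathbb ET)$, where $\xi>0$ is small.

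The positive operator $\Pi(1-T)\Pi$ has diagonal blocks of norm at most $\xi$. By Cauchy–Schwarz, all its blocks have norm at most $\xi$. They also have norm at most $C_Nw(Q,Q')^{-N}$ for every $N$, uniformly in $R\ge1$. Taking geometric means and using Schur's test, we get
$$\|(1-T)\Pi\|^2\le\|\Pi(1-T)\Pi\|\le C\xi^{1/2}.$$
Fix $\xi$ small, independently of $R$. By Lemma 2.2(a), $G=\chi(T\Pi T)$ is an $r$-local orthogonal projection with range in $\operatorname{Ran}T$, and $\|G-\Pi\|<\min(\eta',1)$. In particular, $\operatorname{rank}G=\operatorname{rank}\Pi$.

The operator $T$ has an $r$-kernel. With $Q(x)\in\mathcal Q_{Rr}$ the cube containing $x$, (1.1) gives
$$\|T-\mathbb ET\|_{HS}^2\le Cr^{-n}\int_X\Big(1+\frac{d(x,X\setminus Q(x))}r\Big)^{-1}d\mu(x)\le Cr^{-n}(R^{-1/2}+R^{-\kappa/2}).$$
For large $R$, the spectral subspace on which $|T-\mathbb ET|\le\xi$ therefore has codimension at most $\varepsilon'r^{-n}$. On its intersection with $\operatorname{Ran}1_{J'}(r\Lambda)$ we have $\langle(\mathbb ET)f,f\rangle\ge(1-\xi)\|f\|^2$. The min–max principle gives the rank bound. ∎

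**Proof of Theorem D.** *Construction.* Fix a small $\eta$ and the corresponding $b$ from Proposition 3.2. Let $\varepsilon'>0$. Choose $\gamma$ close to $1$, disjoint compact intervals $J_1,\dots,J_I\subset(\gamma,b/\gamma)$, and intervals $J_i'=[\alpha_i,\alpha_i']\subset\operatorname{int}J_i$, such that
$$\sum_{i:\,J_i\subset[1,\lambda]}\big((\alpha_i')^n-\alpha_i^n\big)\ge\lambda^n-1-\varepsilon'\qquad(1\le\lambda\le b).$$
This holds when the intervals are short and nearly fill $[1,b]$.

Apply Lemma 6.1 with $r=b^{-j}$, tolerances $\eta/I$ and $\varepsilon'/I$, and a common $R$. This gives projections $G_{j,i}$; put $G_j=\sum_iG_{j,i}$. Proposition 3.2 gives $b^{-j}$-local orthogonal projections $P_j$, within $C\eta$ of $\mathcal D_{Rb^{-j}}$, such that
$$E(b^j)+G_j\le P_j\le E(b^{j+1}).$$

For a large $j_0$, the identity is the orthogonal sum of the finite-rank projections
$$E(b^{j_0}),\qquad P_{j_0}-E(b^{j_0})-G_{j_0},\qquad G_{j,i}\ \ (j\ge j_0),\qquad P_j-P_{j-1}-G_j\ \ (j>j_0).$$
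In the range of the first, take an orthonormal basis of eigenfunctions. In the second, take any orthonormal basis. To the others, apply Lemmas 2.1(d) and 2.2 with $\ell=Rb^{1-j}$.

The functions of level $j>j_0$ satisfy (1.2) with $k=0$, uniformly in $j$, and have degrees in $(b^{j-1},b^{j+1}]$. List all the functions in order of non-decreasing degree as $(\psi_k)$.

*The Schauder property.* Apart from finitely many, each partial sum operator equals some $P_{j-1}$ plus a sum of rank-one projections onto functions of levels $j$ and $j+1$. The operator $P_{j-1}$ is local and band-limited, so it has a $b^{-j}$-kernel by Lemma 2.1(d) and (b). The remaining sum has a $b^{-j}$-kernel by (1.2), since there are boundedly many functions for each cube.

The partial sums are therefore uniformly bounded on $L^p$ for $1\le p\le\infty$. The span of the $\psi_k$ contains every eigenfunction, so it is dense in $C(X)$ and in $L^p$ for $p<\infty$. Thus $(\psi_k)$ is a Schauder basis of these spaces.

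*The degrees.* By Weyl's law, if $j_0$ is large, $j\ge j_0$ and $b^j\le\lambda\le b^{j+1}$, then
$$\sum_{i:\,b^jJ_i\subset[0,\lambda]}\operatorname{rank}G_{j,i}\ge\mathcal N(\lambda)-\mathcal N(b^j)-C_X\varepsilon'b^{jn}.$$
Let $\mathcal N'(\lambda)=\#\{k:\deg\psi_k\le\lambda\}$. Summing over the levels gives
$$\mathcal N'(\lambda)\ge\mathcal N(\lambda)-2C_X\varepsilon'\lambda^n\ge\mathcal N\big(\lambda/(1+\varepsilon)\big)\qquad(\lambda\ge b^{j_0}),$$
provided $\varepsilon'$ is small in terms of $\varepsilon$ and $j_0$ is large. For $\lambda\le b^{j_0}$ we have $\mathcal N'(\lambda)=\mathcal N(\lambda)$. Hence $\mathcal N'((1+\varepsilon)\lambda_k)\ge k$ for every $k$, which is the degree bound.

*Sharpness.* Suppose that an orthonormal Schauder basis of $C(X)$ has $\deg\psi_k\le(1+o(1))\lambda_k$. Its partial sums $S_k$ are orthogonal projections, and $\sup_x\int|S_k(x,y)|\,d\mu(y)\le K$ for some $K$.

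Put $\lambda=\max_{i\le k}\deg\psi_i$. Then $S_k\le E(\lambda)$, so Weyl's law gives
$$\|E(\lambda)-S_k\|_{HS}^2=\mathcal N(\lambda)-k=o(\lambda^n).$$
For each fixed $A$, Cauchy–Schwarz yields
$$\iint_{d(x,y)<A/\lambda}|E(\lambda)(x,y)|\,d\mu(x)\,d\mu(y)\le K\mu(X)+o(1).$$
Hörmander's local Weyl law [Hö] gives
$$\lambda^{-n}E(\lambda)\big(x,\exp_x(z/\lambda)\big)\longrightarrow\Phi(z)=(2\pi)^{-n}\int_{|\zeta|\le1}e^{iz\cdot\zeta}\,d\zeta,$$
uniformly for $x\in X$ and $|z|\le A$. It follows that $\int_{|z|<A}|\Phi|\le K$ for every $A$. So $\Phi\in L^1(\mathbb R^n)$, which is impossible because its Fourier transform is discontinuous. ∎
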